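\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[hypertexnames=false]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Orb}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\Lten}{\otimes^{\mathrm{L}}}
\newcommand{\WHS}{\underline{\mathrm{WHS}}}
\newcommand{\WHilb}{\underline{\mathrm{WHilb}}}
\newcommand{\WQuot}{\underline{\mathrm{WQuot}}}
\newcommand{\WHom}{\underline{\mathrm{WHom}}}
\DeclareMathOperator{\spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\coker}{coker}
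\DeclareMathOperator{\length}{length}
\DeclareMathOperator{\Gr}{Gr}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{mainthms}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title{The Witt vector Hilbert stack}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $X$ be an algebraic stack with affine stabilizers over the Witt vectors of a perfect field $k$. We prove that the proper stacks that map quasi-finitely to $X$ and are killed by a power of $p$, flat or not, are parameterized by a perfect algebraic stack over $k$. For projective $X$, the resulting Hilbert and Quot spaces are perfections of projective schemes, and the Hilbert spaces of projective space are connected. This extends the theorems of Grothendieck, Artin, Hartshorne and Hall--Rydh to arbitrary subschemes over Artin rings of mixed characteristic.
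\end{abstract}
\maketitle

\section*{Introduction}
Let $k$ be a perfect field of characteristic $p>0$, let $W=W(k)$, and let $X$ be an algebraic stack locally of finite type over $W$. For a perfect $k$-algebra $R$, put $X_R=X\times_W\spec W(R)$. We call an algebraic stack $Z$ over $W(R)$ \textbf{Witt-flat} if $p$ is nilpotent on $Z$ and $Z\to\spec W(R)$ is pseudo-coherent of Tor-dimension at most one. When $R$ is a field, every stack of finite type on which $p$ is nilpotent is Witt-flat.

The \textbf{Witt vector Hilbert stack}, $\WHS_X$, assigns to $R$ the groupoid of quasi-finite representable morphisms $Z\to X_R$ with $Z$ proper and Witt-flat over $W(R)$. The closed immersions form a subfunctor $\WHilb_X$. Thus $\WHilb_X(k)$ is the set of \emph{all} proper closed substacks of $X$ that are supported in characteristic $p$. We prove the following.

\begin{mainthms}\label{thm:hs}
Suppose that $X$ has quasi-compact and separated diagonal and affine stabilizers. Then $\WHS_X$ is a perfect algebraic stack, locally of finite type over $k$, with quasi-affine diagonal.
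\end{mainthms}

\begin{mainthms}\label{thm:hilb}
Suppose that $X$ has finite diagonal. Then $\WHilb_X$ is a separated perfect algebraic space, locally of finite type over $k$. If $X$ is proper, then $\WHilb_X$ satisfies the valuative criterion for properness.
\end{mainthms}

Let $X\subseteq\PP^N_W$ be a closed subscheme, $G$ a coherent sheaf on $X$, and $\Phi$ a polynomial. Define $\WQuot^\Phi_G(R)$ to be the set of Witt-flat quotients $G_R\to F$ such that
\[
\textstyle\sum_i(-1)^i\length H^i(X_\kappa,F_\kappa(t))=\Phi(t)
\]
for every residue field $\kappa$ of $R$. For $G=\Orb_X$ we write $\WHilb^\Phi_X$.

\begin{mainthms}\label{thm:quot}
The functor $\WQuot^\Phi_G$ is represented by the perfection of a projective $k$-scheme.
\end{mainthms}

\begin{mainthms}\label{thm:conn}
If $X=\PP^N_W$, then every non-empty $\WHilb^\Phi_X$ is geometrically connected.
\end{mainthms}

\begin{mainthms}\label{thm:hom}
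Let $Z$ be a proper algebraic stack over $W/p^n$, and suppose that $X$ has quasi-affine diagonal. Then $\WHom(Z,X)\colon R\mapsto \Hom_W(Z_R,X)$ is a perfect algebraic stack, locally of finite type over $k$, with quasi-affine diagonal.
\end{mainthms}

Theorems \ref{thm:hs} and \ref{thm:hom} rest on a general criterion. For a derived geometric stack $\cM$ over $W$, let $J_m\cM$ be the functor $R\mapsto\cM(W_m(R))$ on perfect $k$-algebras, and let $J_\infty\cM=\varprojlim_m J_m\cM$. This limit is usually infinite-dimensional.

\begin{mainthms}\label{thm:crit}
Let $\cM$ be a derived geometric stack, locally almost of finite presentation over $W$, whose cotangent complex over $W$ vanishes after inverting $p$. Then $J_\infty\cM$ is a geometric perfect stack, locally of finite type over $k$. If $\cM$ is quasi-compact, then $J_\infty\cM$ is a retract of $J_m\cM$ for $m\gg0$.
\end{mainthms}

Two extreme cases of these results were known. If $p=0$ on $X$, then Witt-flatness amounts to flatness and finite presentation over $R$. In that case $\WHS_X$ is the restriction to perfect rings of the Hilbert stack of Hall and Rydh \cite{HR14}, and Theorems \ref{thm:hilb} and \ref{thm:quot} are due to Artin \cite{Art69}, Olsson \cite{Ols05} and Grothendieck \cite{FGA}. If $X=\spec W$ and $G$ is free, then $\WQuot^\Phi_G$ is a bounded part of the Witt vector affine Grassmannian. Zhu \cite{Zhu17} showed that this is an algebraic space, and Bhatt and Scholze \cite{BS17} showed that it is projective. As far as we know, no moduli space of non-flat subschemes of positive dimension in mixed characteristic has been constructed before, even for $X=\PP^N_{\Z_p}$.

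Our proof of Theorem \ref{thm:quot} follows Grothendieck's, with the theorem of Bhatt and Scholze in place of the projectivity of the Grassmannian. The other existence theorems need a different method. There is no Grassmannian to embed into, and Artin's criterion does not apply because perfect rings have no nilpotent elements. Theorem \ref{thm:crit} takes the place of that criterion. The proofs of Theorems \ref{thm:hs}, \ref{thm:hilb} and \ref{thm:hom} do not use the representability of the affine Grassmannian.

\subsection{Background}
Over a field, every proper closed subscheme of $X$ is a point of the Hilbert functor. The representability of this functor \cite{FGA,Art69} was extended to stacks by Olsson \cite{Ols05}, to finite morphisms by Lieblich \cite{Lie06}, and to non-separated targets by Hall and Rydh \cite{HR14}. Later work removed finiteness hypotheses on $X$ \cite{HR15} and gave very general Hom-stacks \cite{HR19,HLP23}.

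For a scheme $X$ over $\Z_p$, these Hilbert functors miss most closed subschemes. A subscheme killed by $p^n$ defines a point with values in $\Z/p^n$ only if it is flat over $\Z/p^n$. The ring $\Z_p[x]/(p,x)^2$, for instance, is flat over no quotient of $\Z_p$. Over $k[\![t]\!]$ one avoids this difficulty by regarding $X/t^n$ as a scheme over $k$. In mixed characteristic there is no such ground field. The subschemes nevertheless vary in evident families.

\begin{ex}
The ideals of colength two in $W[x]$ with radical $(p,x)$ are
\[
(p,x)^2+([a]p+[b]x),\qquad (a:b)\in\PP^1(k).
\]
The quotient is $W/p^2$ when $b\neq0$ and $k[x]/x^2$ when $b=0$. The same formula defines a Witt-flat family over the perfection of $\PP^1_k$. In particular, the order of nilpotence of $p$ is not constant in families.
\end{ex}

The idea of giving such sets a geometric structure over the residue field goes back to Greenberg \cite{Gre61}, who treated the points of a scheme with values in an Artin ring. Lipman \cite{Lip76} did the same for the Picard group of a proper scheme over an Artin ring, in response to a problem of Grothendieck \cite[XIII.5]{SGA2}. On perfect rings, their problems are the cases $Z=\spec W/p^n$ and $X=\mathrm{B}\mathbb{G}_m$ of Theorem \ref{thm:hom}. Submodules of $(W/p^n)^r$ were studied by Haboush \cite{Hab05} and Kreidl \cite{Kre14}. Their work exposed the difficulties caused by Witt vectors of imperfect rings, and the solution in \cite{Zhu17,BS17} uses perfect test rings only. We do the same, and make no claim about canonical models of finite type.

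\begin{ex}
Let $Y$ be a proper algebraic space over $W/p^n$, let $G$ be a coherent sheaf on $Y$, and let $X=\spec_Y(\Orb_Y\oplus G)$ be the split square-zero extension. Witt-flat quotients of $G$ form the closed subspace of $\WHilb_X$ consisting of the subspaces that contain $Y$. So Theorem \ref{thm:hilb} also provides Quot spaces on $Y$. For $Y=\spec W/p^n$, this is a new proof that the bounded parts of the Witt vector affine Grassmannian are algebraic spaces.
\end{ex}

\begin{ex}
Let $X$ be projective over $\Z_p$. By Theorem \ref{thm:quot}, there is a single projective $\mathbb{F}_p$-scheme whose $\mathbb{F}_q$-points, for every $q$, are the closed subschemes of $X\otimes W(\mathbb{F}_q)$ supported in characteristic $p$ with Hilbert polynomial $\Phi$. The proof of Theorem \ref{thm:conn} shows that, for $k$ algebraically closed, every closed subscheme of $\PP^N_{W/p^n}$ of dimension less than $N$ is joined by a chain of rational curves to a subscheme of $\PP^N_k$.
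\end{ex}

\subsection{Outline}
In \S\ref{sec:flat} we establish the basic properties of Witt-flatness. The proof of Theorem \ref{thm:hs} then has four steps.
\begin{enumerate}
\item A retract of a geometric stack is geometric. A functorial form of Newton's method exhibits $J_\infty\cM$ as a retract of $J_m\cM$, which proves Theorem \ref{thm:crit} (\S\ref{sec:crit}). The iteration is modelled on Elkik's \cite{Elk73}. The reduction to a finite level generalizes the one that Zhu makes for matrices.
\item Proper \emph{derived} stacks of Tor-amplitude at most one, quasi-finite over $X$, form a geometric stack $\cH_X$ over $W$ (\S\ref{sec:der}). Here we use the Existence Theorem of \cite{HR14}, and it matters that this theorem has no flatness hypothesis.
\item If $p$ is nilpotent on $X$, then the generic fiber of $\cH_X$ is a point and $\WHS_X=J_\infty\cH_X$ (\S\ref{sec:alg}).
\item For general $X$, the order of nilpotence of $p$ is locally bounded on $\WHS_X$ (\S\ref{sec:alg}).
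\end{enumerate}
Passing from geometric stacks to algebraic stacks and spaces is not formal in perfect geometry, and we do this in Appendix \ref{app}. Theorems \ref{thm:quot} and \ref{thm:conn} are proved in \S\S\ref{sec:proj}--\ref{sec:conn}, which use no derived geometry.

\subsection{Notation}
The letters $R$ and $R'$ always denote perfect $k$-algebras, and $W_m(R)=W(R)/p^m$. A subscript $R'$ denotes base change to $W(R')$. A morphism of perfect schemes is \textbf{pfp} if it is the perfection of a finitely presented morphism, and \textbf{perfectly finite} if that morphism can be taken finite. It is \textbf{perfectly smooth} if, \'etale-locally on the source, it is \'etale over the perfection of an affine space over the target \cite[App.~A]{Zhu17}.

A \textbf{perfect algebraic stack} is an \'etale stack in groupoids on perfect $k$-algebras that has representable diagonal and receives a perfectly smooth surjection from a perfect scheme. It is \textbf{locally of finite type} if this scheme can be taken locally pfp over $k$.

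We use the higher, or \textbf{geometric}, stacks of \cite[\S1.3.3]{TV08} in three settings: over animated (simplicial commutative) $W$-algebras, over discrete $W$-algebras, and over perfect $k$-algebras with perfectly smooth atlases. The $(-1)$-geometric stacks are the affine schemes. A stack is $n$-geometric if its diagonal is $(n-1)$-geometric and it has a smooth atlas by affine schemes. We include in the word ``geometric'' the condition of being, respectively, locally almost of finite presentation, locally of finite presentation, and locally pfp. Geometric morphisms are stable under composition and base change, and can be recognized \'etale-locally on the target. For derived objects we use homological indexing, and $Z^\cl$ is the classical truncation of $Z$.

\section{Witt-flat modules}\label{sec:flat}
In this section we show that Witt-flatness has the formal properties of flatness that a moduli problem requires. Let $P=W(R)[x_1,\dots,x_d]$.

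\begin{defn}
A $P$-module $F$ is \textbf{Witt-flat} if it is killed by a power of $p$, is pseudo-coherent over $P$, and has Tor-dimension at most one over $W(R)$.
\end{defn}

A finitely presented $P$-module that is flat over $W(R)$ is pseudo-coherent, by noetherian approximation. Hence $F$ is Witt-flat exactly when $F=P^r/K$, where $K$ is finitely presented, is flat over $W(R)$, and contains $p^nP^r$ for some $n$. The kernel of every surjection $P^r\to F$ then has these properties. Witt-flat modules are closed under extensions. The condition is local for the smooth topology, so it makes sense for sheaves on algebraic stacks of finite presentation over $W(R)$.

\begin{lem}\label{lem:flat}
Let $F$ be a $P$-module killed by $p^n$.
\begin{enumerate}
\item\label{f:bc} If $F$ is Witt-flat and $R'$ is an $R$-algebra, then $F_{R'}$ is Witt-flat and
\[
F_{R'}=F\Lten_{W(R)}W(R')=\Tor_1^{W(R)}(F,W_n(R')).
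\]
If $R\to R'$ is injective, then so is $F\to F_{R'}$.
\item\label{f:p} If $n=1$, then $F$ is Witt-flat if and only if it is finitely presented and flat over $R$.
\item\label{f:val} Suppose that $R$ is a valuation ring, that $F$ is finitely generated, and that $[a]$ is injective on $F$ for all non-zero $a\in R$. Then $F$ is Witt-flat.
\item\label{f:trunc} Let $m>n$, and let $K$ be a finitely presented $P/p^m$-module that is flat over $W_m(R)$. If $F$ is the cokernel of a map $\alpha\colon K\to P/p^m$ whose kernel is killed by $p^n$, then $F$ is Witt-flat.
\end{enumerate}
\end{lem}
\begin{proof}
For \eqref{f:bc}, write $F=P^r/K$. The map $K_{R'}\to P^r_{R'}$ has $p$-torsion free source and becomes an isomorphism after inverting $p$, so it is injective. This gives Witt-flatness and the first equality. It follows that $F\Lten W_n(R')$ is the cone of $p^n$ on $F_{R'}$, which gives the second. The last assertion holds because $\Tor_1^{W(R)}(F,-)$ is left exact.

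For \eqref{f:p}, a flat $R$-module has Tor-dimension at most one over $W(R)$, and $P/p$ is a perfect $P$-module. This proves sufficiency. Conversely, let $F=P^r/K$ be Witt-flat. By \eqref{f:bc}, the map of finitely presented modules $K/pP^r\to(P/p)^r$ is injective on every fiber over $\spec R$. Its cokernel $F$ is therefore flat \cite[IV.11.3.7]{EGA}.

For \eqref{f:val}, the module $p^{n-1}F$ is finitely generated over $P/p$ and torsion free over $R$. It is thus flat and finitely presented \cite[Tag 053E]{Stacks}, and so Witt-flat. The kernel of $F\to p^{n-1}F$ is then finitely generated and killed by $p^{n-1}$. We conclude by induction on $n$.

For \eqref{f:trunc}, write $F=P/I$. Then $K$ surjects onto $I/p^mP$, so $I$ is finitely generated. Since $K$ is flat over $\Z/p^m$, we have $\ker\alpha\subseteq p^{m-n}K\subseteq pK$. Since $p^n\in I$, we have $p^mP\subseteq pI$. Hence $I/pI=K/pK$, which is finitely presented and flat over $R$. Now $I$ has no $p$-torsion, $I/pI$ is flat over $R$, and $I[1/p]=P[1/p]$ is flat over $W(R)[1/p]$. So $I$ is flat over $W(R)$.

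It remains to see that $I$ is finitely presented. Choose finitely many generators of $I$, one of which is $p^n$, and let $M$ be their module of relations. The finitely many Koszul relations generate a submodule containing $p^nM$. Since $I$ has no $p$-torsion, $M/pM$ is the module of relations of $I/pI$, and so it is finitely generated. Thus $M/p^nM$ is finitely generated, and so is $M$.
\end{proof}

The next result controls the diagonals of our stacks. Its second part is the analogue of \cite[Prop.~5.1]{HR14}.

\begin{prop}\label{prop:sec}
Let $Z$ be a proper Witt-flat algebraic stack over $W(R)$.
\begin{enumerate}
\item\label{s:hom} If $E$ is a finitely presented $\Orb_Z$-module, then $R'\mapsto\Hom(E_{R'},\Orb_{Z_{R'}})$ is represented by an affine pfp $R$-scheme.
\item\label{s:sec} If $Q\to Z$ is quasi-affine and finitely presented, then the functor of sections of $Q_{R'}\to Z_{R'}$ is represented by a quasi-affine pfp $R$-scheme.
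\end{enumerate}
\end{prop}
\begin{proof}
Choose a finitely generated $W$-subalgebra $B\subseteq W(R)$ and models $Z_B$, $E_B$ and $Q_B$, with $Z_B$ proper over $B$ and $Q_B$ quasi-affine over $Z_B$ \cite[App.~B]{Ryd15}. Let $\spec P/K$ be a smooth cover of $Z$. After enlarging $B$, the map $K\to P$ descends to a map $K_B\to B[x]$ whose source is $B$-flat and whose cokernel defines a smooth cover of $Z_B$ \cite[IV.11.2.6]{EGA}. This map is injective because $K_B\subseteq K$. So $Z_B$ has Tor-dimension at most one over $B$, and $Z_{R'}$ is its derived base change.

By \cite[Thm.~B]{Hal14}, which applies to proper stacks of finite Tor-dimension over a ring with a dualizing complex, there is a pseudo-coherent complex $C$ of $B$-modules with
\[
\RHom(E_B,\Orb_{Z_B}\Lten_BM)\cong\RHom_B(C,M)
\]
naturally in the $B$-module $M$. The left side has no cohomology below degree $-1$, so $C$ has none above degree $1$. Therefore
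\[
\Hom(E_B,\Tor^B_1(\Orb_{Z_B},M))=\Hom_B(H^1(C),M).
\]
Take $M=W_n(R')$, where $p^n=0$ on $Z$. By Lemma \ref{lem:flat}\eqref{f:bc}, the left side is the functor in \eqref{s:hom}. A finite presentation of $H^1(C)$ identifies the right side with the kernel of a linear map $W_n(R')^a\to W_n(R')^b$. This proves \eqref{s:hom}.

For \eqref{s:sec}, write $Q_B$ as an open substack of an affine $Z_B$-stack $\overline Q$ of finite type. There are coherent sheaves $E$ and $E'$ such that $\overline Q$ is cut out in $\spec\operatorname{Sym}E$ by a map $E'\to\operatorname{Sym}E$. The sections of $\overline Q$ then form the zero fiber of a morphism between the two schemes attached to $E$ and $E'$ by \eqref{s:hom}. Since $Z$ is proper and finitely presented, the sections that land in $Q$ form a quasi-compact open subscheme.
\end{proof}

\section{An algebraicity criterion}\label{sec:crit}
In this section we prove Theorem \ref{thm:crit}. We begin with two formal lemmas.

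\begin{lem}\label{lem:retract}
Let $T$ be a perfect affine scheme. A retract of an $n$-geometric perfect stack over $T$ is $n$-geometric over $T$.
\end{lem}
\begin{proof}
Let $i\colon\cX\to\cY$ and $r\colon\cY\to\cX$ satisfy $ri\simeq\mathrm{id}$, with $\cY$ being $n$-geometric. If $n=-1$, then $\cX$ is the equalizer of $\mathrm{id}$ and $ir$, so it is affine and pfp.

Let $n\geq0$. For two points $a,b$ of $\cX$ with values in an affine $T$-scheme, the stack of isomorphisms from $a$ to $b$ is a retract of the stack of isomorphisms from $ia$ to $ib$. By induction, the diagonal of $\cX$ is $(n-1)$-geometric. Factoring $r$ through its graph, we see that $r$ is $n$-geometric. As $i$ is a section of $r$, it is a base change of the diagonal of $r$, and hence it is $(n-1)$-geometric. So the composite $\cX\to\cY\to T$ is $n$-geometric.
\end{proof}

\begin{lem}\label{lem:green}
For $m<\infty$, the functor $J_m$ takes $n$-geometric stacks over $W$ to $n$-geometric perfect stacks over $k$. It preserves smooth morphisms.
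\end{lem}
\begin{proof}
Only the values on discrete rings matter. The functor $J_m$ commutes with fiber products and disjoint unions. The \'etale $W_m(R)$-algebras are the rings $W_m(R')$ with $R'$ \'etale over $R$. So $J_m$ preserves sheaves and their epimorphisms, and for an \'etale morphism of schemes $U\to V$ we have $J_mU=J_mV\times_{J_1V}J_1U$. Witt coordinates identify $J_m\Aff^d$ with the perfection of $\Aff^{dm}_k$. Hence $J_m$ takes affine schemes of finite type to affine pfp schemes, and smooth morphisms between them to perfectly smooth morphisms. The lemma follows by induction on $n$, applying $J_m$ to atlases and diagonals.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:crit}]
The quasi-compact open substacks of $\cM$ give a filtered open cover of $J_\infty\cM$. By Lemmas \ref{lem:retract} and \ref{lem:green}, it is thus enough to prove the last assertion.

Let $f\colon\cM\to\cN$ be either the structure morphism or the diagonal of $\cM$. Its cotangent complex $L_f$ is $L_{\cM/W}$ or $L_{\cM/W}[1]$. The complex $L=\tau_{\leq1}(L_f|_{\cM^\cl})$ is bounded, and its homology sheaves are coherent and vanish after inverting $p$. By quasi-compactness, each of them is killed by a power of $p$. Induction on the amplitude now gives an integer $c$ such that $p^c\colon L\to L$ is null-homotopic. We fix a $c$ that works for both choices of $f$, and we fix null-homotopies.

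Put $\cY_b=J_b\cM\times_{J_b\cN}J_\infty\cN$, so that $\varprojlim_b\cY_b=J_\infty\cM$. We claim that for $b>2c$ there is a morphism
\begin{equation}\label{eq:newton}
\cY_b\longrightarrow J_\infty\cM\qquad\text{over }\cY_{b-c}.
\end{equation}

Let $y\in\cY_b(R)$ have underlying point $x\in\cM(W_b(R))$. The kernel of $W_{2b}(R)\to W_b(R)$ has square zero, and division by $p^b$ identifies it with $W_b(R)$. The space of lifts of $y$ to $\cY_{2b}(R)$ is therefore the space of null-homotopies of an obstruction map
\[
o_b(y)\colon x^*L_f\longrightarrow W_b(R)[1].
\]
This description is functorial in $R$, in $y$, and in the square-zero extension. The target of $o_b(y)$ is $1$-truncated, so we may replace $L_f$ by $L$.

Let $a=b-c$, and let $\bar y\in\cY_a(R)$ be the image of $y$. The extension $W_{2b}(R)\to W_b(R)$ maps to the extension $W_{2a}(R)\to W_a(R)$. On kernels, this map is $p^c$ times the projection $q\colon W_b(R)\to W_a(R)$. Hence $o_a(\bar y)$ corresponds to $q\circ o_b(y)\circ p^c$. The fixed null-homotopy of $p^c$ on $L$ thus determines a lift of $\bar y$ to $\cY_{2a}(R)$, functorially in $R$ and $y$. We have constructed a morphism $\cY_b\to\cY_{2(b-c)}$ over $\cY_{b-c}$.

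Now set $b_0=b$ and $b_{i+1}=2(b_i-c)$. This sequence is strictly increasing because $b>2c$. The composites $\cY_{b_0}\to\cY_{b_i}\to\cY_{b_i-c}$ are compatible as $i$ varies, and their limit is \eqref{eq:newton}.

Apply the claim to the structure morphism, with $b+c$ in place of $b$. We obtain $s\colon J_{b+c}\cM\to J_\infty\cM$ over $J_b\cM$. Let $\pi\colon J_\infty\cM\to J_{b+c}\cM$ be the projection. Then $(\mathrm{id},s\pi)$ defines a morphism
\[
J_\infty\cM\longrightarrow J_\infty\cM\times_{J_b\cM}J_\infty\cM,
\]
whose target is the stack $\cY_b$ attached to the diagonal. By the claim for the diagonal, $(\mathrm{id},s\pi)\colon J_\infty\cM\to J_\infty\cM\times J_\infty\cM$ factors through the diagonal of $J_\infty\cM$. This says that $s\pi\simeq\mathrm{id}$.
\end{proof}

\section{The derived Hilbert stack}\label{sec:der}
In this section, $X$ is as in Theorem \ref{thm:hs} and tensor products are derived unless we say otherwise. For an animated $W$-algebra $B$, write $X\otimes B$ for the derived base change. Derived Hilbert schemes of flat families are constructed in \cite{CK02,Lur04}. We need a larger stack, which has more classical points.

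\begin{defn}
Let $\cH_X(B)$ be the space of representable morphisms of derived stacks $Z\to X\otimes B$ such that
\begin{enumerate}
\item[(i)] $Z^\cl$ is proper over $\pi_0B$ and quasi-finite over $(X\otimes B)^\cl$; and
\item[(ii)] $Z$ is locally almost of finite presentation and of Tor-amplitude at most one over $B$.
\end{enumerate}
\end{defn}

The morphism $Z\to X\otimes B$ is separated and quasi-finite, so it is representable by derived schemes. Let $\spec E$ be a smooth chart of $Z$, and choose a map $B[x_1,\dots,x_d]\to E$ that is surjective on $\pi_0$. Condition (ii) says that the fiber $K$ of this map is almost perfect over $B[x]$ and flat over $B$. For discrete $B$, this means that $K$ is an ordinary finitely presented $B[x]$-module, flat over $B$.

We use Pridham's form of Lurie's representability theorem \cite{Lur04,Pri12a}, as stated in \cite[\S2.1]{Pri12b}. Let $\cM$ be a functor from animated $W$-algebras to spaces. Assume the following.
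\begin{enumerate}
\item[(a)] On discrete rings, $\cM$ is an \'etale sheaf that is $n$-truncated for some $n$ and preserves filtered colimits.
\item[(b)] If $A\to B$ is a square-zero extension and $C\to B$ is arbitrary, then $\cM(A\times_BC)\simeq\cM(A)\times_{\cM(B)}\cM(C)$.
\item[(c)] At each point with values in a discrete $W$-algebra $B$ of finite type, the tangent cohomology groups $D^i(M)$ commute with filtered colimits of $B$-modules $M$ and with \'etale base change. They are finite when $M$ is.
\item[(d)] For every complete noetherian local $W$-algebra $(A,\fm)$, we have $\cM(A)\simeq\varprojlim_r\cM(A/\fm^{r})$.
\end{enumerate}
Then there is a derived geometric stack with the same values on discrete rings and the same tangent cohomology as $\cM$. We use nothing else about it, and denote it by the same letter.

\begin{thm}\label{thm:der}
The functor $\cH_X$ satisfies {\rm(a)--(d)}, and so is a derived geometric stack over $W$.
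\end{thm}
\begin{proof}
\textbf{Condition (a).} \'Etale descent holds for representable morphisms and for the conditions (i) and (ii). If $B$ is discrete, then $\Orb_Z$ is $1$-truncated, so $\cH_X(B)$ is $2$-truncated.

Let $B=\varinjlim B_i$ be a filtered colimit of discrete rings. Since every $Z$ is quasi-compact, we may assume that $X$ is. Consider the relative derived schemes over $X\otimes B$ that are $1$-truncated and finitely presented as $1$-truncated objects. By the usual limit argument (cf.\ \cite[\S4.4]{SAG}), their category is the colimit of the corresponding categories over the $B_i$. The transition functors are base change followed by $\tau_{\leq1}$.

So let $Z_i$ be such an object whose image $Z$ lies in $\cH_X(B)$. We must show that its image $Z_j$ lies in $\cH_X(B_j)$ for $j\gg0$. Condition (i) descends by \cite[App.~B]{Ryd15}. On a chart of $Z_i$, the fiber $K_i$ is a finitely presented $B_i[x]$-module, and the fibers for $Z_j$ and $Z$ are its ordinary base changes. So (ii) descends by \cite[IV.11.2.6]{EGA}.

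\textbf{Condition (b).} The corresponding patching statement for connective modules is \cite[Thm.~16.2.0.2]{SAG}. It passes to animated algebras, because the tensor products and fiber products involved are computed on underlying modules. The map $A\times_BC\to C$ is a nilpotent thickening, so the statement globalizes to relative derived schemes over $X$. For the same reason, (i) and (ii) can be checked after base change to $C$ \cite[Prop.~2.7.3.2]{SAG}.

\textbf{Condition (c).} The space of deformations of $Z\to X\otimes B$ over $B\oplus M$ is $\Map(L_{Z/X\otimes B},\Orb_Z\otimes_BM[1])$. Hence
\[
D^i(M)=\Ext^{i+1}(L_{Z/X\otimes B},\Orb_Z\otimes_BM).
\]
The first argument is almost perfect, and the second has homology only in degrees $0$ and $1$. So these groups commute with filtered colimits and flat base change. They are finite for finite $M$, by the finiteness of coherent cohomology on proper stacks \cite[Thm.~1.2]{Ols05}.

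\textbf{Condition (d).} Put $A_r=A/\fm^{r}$ and $\kappa=A/\fm$. The Existence Theorem \cite[Thm.~4.3]{HR14} states that classical quasi-finite representable morphisms $Y\to(X\otimes A)^\cl$, with $Y$ proper over $A$, are equivalent to compatible systems of such morphisms over the $A_r$. No flatness is assumed. We may therefore fix $Y$, and compare the objects on the two sides of (d) whose truncations are given by $Y$.

Let $L$ be the cotangent complex of $Y$ over $X\otimes A$; it is almost perfect. A derived stack $Z$ over $X\otimes A$, with $Z^\cl=Y$ and $\Orb_Z$ $1$-truncated, is a square-zero extension of $Y$. It is thus the same as a \emph{pair} $(N,\eta)$, where $N=\pi_1\Orb_Z$ and $\eta\colon L\to N[2]$. We consider only pairs with $N$ coherent. Such a $Z$ lies in $\cH_X(A)$ if and only if
\begin{equation}\label{eq:fiber}
\Orb_Z\otimes_A\kappa\ \text{ is $1$-truncated.}
\end{equation}
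Indeed, by the local criterion for flatness, \eqref{eq:fiber} says that the modules $K$ are $A$-flat along the closed fiber. The flat locus is open and $Y$ is proper, so they are then flat everywhere.

Define a \emph{formal pair} to be a coherent sheaf $(N_r)_r$ on the completion of $Y$, together with a point of $\varprojlim_r\Map(L,N_r[2])$. Grothendieck's existence theorem and the theorem on formal functions hold on $Y$ (\cite[Thm.~1.4]{Ols05}, \cite[\S11]{Ols07}). So completion is an equivalence from pairs to formal pairs. It remains to identify the formal pairs that satisfy \eqref{eq:fiber} with the compatible systems of objects of $\cH_X(A_r)$.

Let $U\to X$ be smooth with $U$ affine, let $\spec C$ be open in $Y\times_XU$, and let $\widehat C$ be the $\fm$-adic completion of $C$. The complex $L_{\widehat C/C}$ vanishes modulo $\fm$. Hence a formal pair on $\spec C$ is the same as a $1$-truncated $\Orb(U)\otimes A$-algebra $\widehat E$ with $\pi_0\widehat E=\widehat C$ and $\pi_1\widehat E$ finite over $\widehat C$. We send it to the system $(\widehat E\otimes_AA_r)_r$. This construction is natural in $(U,C)$, and on pairs it agrees with base change. Formal pairs and compatible systems both satisfy descent, so it is enough to treat $\spec C$.

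Choose a surjection $A[x]\to C$. If $\widehat E$ satisfies \eqref{eq:fiber}, then the fiber of $A[x]^\wedge\to\widehat E$ is a finite module that is flat over $A$, again by the local criterion. So each $\widehat E\otimes_AA_r$ satisfies (ii), and $\widehat E$ is their limit.

Conversely, let $(E_r)$ be a compatible system satisfying (ii), and lift the variables $x$ compatibly to the $E_r$. The fibers $K_r$ of $A_r[x]\to E_r$ form an adic system of finite modules, with $K_r$ flat over $A_r$. Their limit $\widehat K$ is finite over $A[x]^\wedge$, is flat over $A$, and has reductions $K_r$. The algebra $\widehat E=\varprojlim E_r$ is the cofiber of $\widehat K\to A[x]^\wedge$. It is therefore of the required kind, and $\widehat E\otimes_AA_r\simeq E_r$. The two constructions are mutually inverse.
\end{proof}

\section{Algebraicity of the Witt vector Hilbert stack}\label{sec:alg}
We can now prove Theorems \ref{thm:hs}, \ref{thm:hilb} and \ref{thm:hom}. An object of $\WHS_X(R)$ is in particular an object of $\cH_X(W(R))$. Derived reduction modulo powers of $p$ thus gives a morphism $\WHS_X\to J_\infty\cH_X$.

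\begin{lem}\label{lem:ident}
If $p^n=0$ on $X$, then $\WHS_X\to J_\infty\cH_X$ is an equivalence.
\end{lem}
\begin{proof}
Let $(Z_m)\in J_\infty\cH_X(R)$. For $m>n$, the truncation $Z=Z_m^\cl$ does not depend on $m$. It is proper over $W(R)$ and quasi-finite over $X_R$. Choose compatible charts $\spec E_m$ and compatible maps $P/p^m\to E_m$ that are surjective on $\pi_0$, and let $K_m$ be their fibers. The ring $\pi_0E_m$ is killed by $p^n$, and hence so is its module $\pi_1E_m$. These two groups are the cokernel and the kernel of $K_m\to P/p^m$. So $Z$ is Witt-flat by Lemma \ref{lem:flat}\eqref{f:trunc}. This defines a morphism $J_\infty\cH_X\to\WHS_X$, which is clearly a left inverse.

Flatness of $K_m$ gives $\pi_1E_m\subseteq p^{m-n}K_m$, so $\pi_1E_m\to\pi_1E_{m-n}$ is zero. Therefore $E=\varprojlim E_m$ is discrete, and it is the coordinate ring of the corresponding chart of $Z$. On the other hand, $E$ is the cofiber of $\varprojlim K_m\to\varprojlim P/p^m$. Both terms are $p$-torsion free, with reductions $K_m$ and $P/p^m$. Hence the canonical maps $E\Lten_{W(R)}W_m(R)\to E_m$ are equivalences. They glue to natural equivalences $Z\Lten W_m(R)\simeq Z_m$, so our left inverse is also a right inverse.
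\end{proof}

\begin{rem}
The first half of this proof makes the retraction of Theorem \ref{thm:crit} explicit in this case. Derived reduction and classical truncation exhibit $\WHS_X$ as a retract of $J_{n+1}\cH_X$.
\end{rem}

\begin{proof}[Proof of Theorem \ref{thm:hs}]
Let $Z_1,Z_2\in\WHS_X(R)$. An $X_R$-morphism $Z_1\to Z_2$ is a section of $Z_1\times_{X_R}Z_2\to Z_1$, which is quasi-affine and finitely presented. By Proposition \ref{prop:sec}\eqref{s:sec}, these morphisms form a quasi-affine scheme. Pairs of mutually inverse morphisms form a closed subscheme of a product of two such schemes. So the diagonal of $\WHS_X$ is quasi-affine.

Suppose first that $p$ is nilpotent on $X$. If $p$ is invertible in $B$, then $X\otimes B$ is empty and $\cH_X(B)$ is a point. Thus the cotangent complex of $\cH_X$ vanishes after inverting $p$. By Theorem \ref{thm:der}, Theorem \ref{thm:crit} and Lemma \ref{lem:ident}, the stack $\WHS_X$ is geometric. It is algebraic by Proposition \ref{prop:stack}.

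In general, $\WHS_X$ is the increasing union of the substacks $\WHS_{X_n}$, where $X_n\subseteq X$ is cut out by $p^n$. Let $Z\in\WHS_X(\kappa)$, with $\kappa$ an algebraically closed field. It suffices to find an open substack that contains $Z$ and lies in some $\WHS_{X_n}$.

Since $W(\kappa)$ is strictly henselian, there is a smooth chart $U=\spec B$ of $\cH_X^\cl$ such that $Z$ is induced by a map $u\colon B\to W(\kappa)$. Let $Z_B$ be the classical truncation of the universal family over $U$. Its image in $U$ is closed and does not contain the prime $\ker u$. So there is an $f\in B$ that is zero on $Z_B$ and has $u(f)\neq0$. Let $n$ be the valuation of $u(f)$.

Let $\Omega\subseteq J_{n+1}U$ be the open locus where the truncated Witt vector given by $f$ is non-zero. By Lemma \ref{lem:green}, its image in $J_{n+1}\cH_X$ is open. The preimage $\mathcal U$ of this image in $\WHS_X$ is an open substack containing $Z$.

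At a geometric point of $\Omega$, the value of $f$ divides $p^n$. So if $Z'$ is a geometric point of $\mathcal U$, then $p^n$ kills $\Orb_{Z'}/p^{n+1}$. As $p$ is nilpotent, $p^n=0$ on $Z'$. Now let $Z'\in\mathcal U(R)$. By Proposition \ref{prop:sec}\eqref{s:hom}, the function $p^n$ on $Z'$ is a section of an affine $R$-scheme. It agrees with the zero section at every point and $R$ is reduced, so it is zero. Thus $\mathcal U\subseteq\WHS_{X_n}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hilb}]
Since $X$ is separated, every object $Z\to X_R$ of $\WHS_X$ is a finite morphism. By Nakayama's lemma and properness, $\WHilb_X$ is open in $\WHS_X$. Let $Z_1,Z_2\in\WHilb_X(R)$. We have $Z_2\subseteq Z_1$ exactly when the ideal of $Z_1$, which is finitely presented, maps to zero in $\Orb_{Z_2}$. This is a closed condition by Proposition \ref{prop:sec}\eqref{s:hom}. So the diagonal of $\WHilb_X$ is a closed immersion.

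By Proposition \ref{prop:space}, it remains to prove descent along a perfectly finite surjection $\spec R'\to\spec R$. Let $Z'\in\WHilb_X(R')$ have equal pullbacks to $R'\otimes_RR'$, and let $p^n=0$ on $Z'$. Choose a smooth affine chart of $X$ and embed it in an affine space. On this chart, $Z'$ is given by an ideal $I'\subseteq P_{R'}$. Put $m=n+1$ and $K'=I'/p^mI'$. The inclusion of $I'$ and multiplication by $p^n$ induce maps
\[
\alpha'\colon K'\to P_{R'}/p^m,\qquad\beta'\colon P_{R'}/p^m\to K',
\]
and both of their composites equal $p^n$. The module $K'$ is finitely presented and flat over $W_m(R')$, so it is perfect over $P_{R'}/p^m$. The triple $(K',\alpha',\beta')$ carries a descent datum.

The map $R\to R'$ is descendable \cite[\S11]{BS17}. Since nilpotent thickenings are descendable, so is $W_m(R)\to W_m(R')$. Its derived \v Cech nerve is obtained by applying $W_m$ to the ordinary \v Cech nerve of $R\to R'$, because perfect rings are Tor-independent \cite[\S3]{BS17}. Perfect complexes descend along descendable maps and their base changes \cite[\S3.3]{Mat16}. So the triple descends to $(K,\alpha,\beta)$, where $K$ is a perfect complex over $P/p^m$.

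The fibers of $K$ over the points of $\spec R$ are concentrated in degree zero. Hence $K$ is a finitely presented module, flat over $W_m(R)$. The existence of $\beta$ shows that $p^n$ kills the kernel and the cokernel of $\alpha$. By Lemma \ref{lem:flat}\eqref{f:trunc}, $\coker\alpha=P/I$ is Witt-flat, and its base change is $P_{R'}/I'$.

By Lemma \ref{lem:flat}\eqref{f:bc}, any ideal with these properties equals $P\cap I'$. So $I$ contains the ideal of the chart, and the ideals obtained on different charts glue. We get a unique Witt-flat closed substack $Z\subseteq X_R$ with $Z_{R'}=Z'$. It is proper because $Z'$ surjects onto it.

Finally, let $X$ be proper, let $V$ be a perfect valuation ring with fraction field $\kappa$, and let $Z\in\WHilb_X(\kappa)$. The ring $W_n(\kappa)$ is the localization of $W_n(V)$ at the elements $[a]$ with $a\neq0$. So the schematic image of $Z$ in $X_V$ extends $Z$, and it is Witt-flat by Lemma \ref{lem:flat}\eqref{f:val}.
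\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hom}]
The stack $Z$ is proper and of Tor-dimension at most one over $W$. For a proper source of finite Tor-amplitude over a G-ring, and a target locally of finite type with quasi-affine diagonal, the derived mapping stack is geometric \cite[Thm.~5.1.1]{HLP23}. So $\cM=\Map_W(Z,X)$ is geometric. Its generic fiber is a point, and hence $J_\infty\cM$ is geometric by Theorem \ref{thm:crit}.

For $m\geq n$, the ring $W/p^n\Lten_WW/p^m$ is the split extension of $W/p^n$ by $(W/p^n)[1]$, and the transition maps act on $\pi_1$ by multiplication by $p$. This pro-ring is therefore isomorphic to $W/p^n$. It follows that
\[
J_\infty\cM(R)=\varprojlim_m\Map_W(Z_R\Lten_WW/p^m,X)=\Hom_W(Z_R,X).
\]
The diagonal of this stack is quasi-affine by Proposition \ref{prop:sec}\eqref{s:sec}. Now apply Proposition \ref{prop:stack}.
\end{proof}

\section{Projectivity}\label{sec:proj}
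In this section we prove Theorem \ref{thm:quot}. We write $\PP=\PP^N_W$ and $V_t=H^0(\PP_R,\Orb(t))^r$.

Let $F=\Orb^r/K$ be a Witt-flat sheaf on $\PP_R$. Then $K$ is finitely presented and flat over $W(R)$. So $\mathrm R\Gamma(K(t))$ and $\mathrm R\Gamma(F(t))$ are perfect complexes whose formation commutes with base change. The second is acyclic after inverting $p$. Locally on $\spec R$, its determinant therefore gives a unit of $W(R)[1/p]$, whose valuation at a point is the value at $t$ of the Hilbert polynomial. The valuations of this unit and of its inverse are both upper semicontinuous. Thus the Hilbert polynomial is locally constant.

We need two lemmas. The first is Mumford's bound \cite[Lect.~14]{Mum66}, with lengths in place of dimensions.

\begin{lem}\label{lem:reg}
There is an integer $m\geq0$, depending only on $N$, $r$ and $\Phi$, such that $K$ is $m$-regular for every perfect field $\kappa$ over $k$ and every $\Orb^r/K\in\WQuot^\Phi_{\Orb^r}(\kappa)$.
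\end{lem}
\begin{proof}
We may assume that $\kappa$ is infinite. For $N=0$ take $m=0$. Otherwise, choose a hyperplane $H$ over $W(\kappa)$ that avoids the associated points of $F=\Orb^r/K$. Then $K|_H\subseteq\Orb_H^r$, and the quotient has Hilbert polynomial $\Phi(t)-\Phi(t-1)$. By induction, $K|_H$ is $m_1$-regular for a uniform $m_1\geq0$.

The sequence $0\to K(-1)\to K\to K|_H\to0$ and Serre vanishing give $H^i(K(t))=0$ for $i\geq2$ and $t\geq m_1-i$. So $F(m_1)$ has no higher cohomology. The group $H^1(K(m_1))$ is a quotient of $H^0(F(m_1))$, and hence has length at most $\Phi(m_1)$.

For $t>m_1$, the map $H^1(K(t-1))\to H^1(K(t))$ is surjective. If it is injective, then $H^0(K(t))\to H^0(K|_H(t))$ is surjective. By the regularity of $K|_H$, the same then holds in all higher degrees, and Serre vanishing forces $H^1(K(t-1))=0$. So the length drops at each step until it is zero, and we can take $m=m_1+\Phi(m_1)+1$.
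\end{proof}

Let $\Lambda\subseteq W(R)^a$ be a finitely generated submodule that contains $p^nW(R)^a$ for some $n$. Its \textbf{colength} at $y\in\spec R$ is the length of $(W(R)^a/\Lambda)_{\kappa(y)}$.

\begin{lem}\label{lem:length}
The colength is upper semicontinuous. If it is constant, with value $\ell$, then $\Lambda$ is projective and contains $p^\ell W(R)^a$.
\end{lem}
\begin{proof}
The colength at $y$ is the least valuation at $y$ of an $a\times a$ minor of a matrix of generators. This gives semicontinuity. Suppose that it is constant. Since $R$ is reduced, all the minors are divisible by $p^\ell$, and they then generate the ideal $(p^\ell)$. So $p^\ell$ kills the quotient. Locally on $\spec W(R)$, one minor is a non-zero divisor that divides all the others. By Cramer's rule, the corresponding generators form a basis of $\Lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:quot}]
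First let $X=\PP$ and $G=\Orb^r$. We may assume that the functor is non-empty. Take $m$ as in Lemma \ref{lem:reg}. Let $\Gr(R)$ be the set of finite projective submodules of $V_m$ that contain $p^{\Phi(m)}V_m$. By \cite[Thm.~1.1]{BS17}, $\Gr$ is the perfection of a projective $k$-scheme.

For $\Lambda\in\Gr(R)$, let $\Lambda_\bullet\subseteq\bigoplus_{t\geq m}V_t$ be the graded submodule that it generates. Let $\Sigma\subseteq|\Gr|$ be the set of points at which $\Lambda_t$ has colength $\Phi(t)$ for all $t\geq m$. We will show that $\Sigma$ is closed and represents $\WQuot^\Phi_G$.

Let $\Orb^r/K\in\WQuot^\Phi_G(R)$ and $t\geq m$. Every maximal ideal of $W(R)$ contains $p$. So by Lemma \ref{lem:reg}, $H^0(K(t))$ is finite projective, commutes with base change, and has colength $\Phi(t)$ everywhere. By Lemma \ref{lem:length}, $\Lambda=H^0(K(m))$ lies in $\Gr(R)$. Regularity and Nakayama's lemma give $H^0(K(t))=\Lambda_t$. We obtain a monomorphism $\WQuot^\Phi_G\to\Gr$ with image in $\Sigma$.

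Conversely, let $\Lambda\in\Gr(R)$ map $\spec R$ into $\Sigma$. By Lemma \ref{lem:length}, every $\Lambda_t$ is finite projective. Over a residue field $\kappa$, the graded module $\Lambda_\bullet$ defines a subsheaf $K_\kappa\subseteq\Orb^r$ whose quotient has Hilbert polynomial $\Phi$. Comparing colengths, we find that $(\Lambda_t)_\kappa=H^0(K_\kappa(t))$ for $t\geq m$.

Consider the Koszul complex of $\Lambda_\bullet$ with respect to the homogeneous coordinates. In each degree $t>m+N$, it is a bounded complex of finite projective $W(R)$-modules. Its base change to $W(\kappa)$ is the complex of global sections of an exact complex of acyclic sheaves. It is therefore exact over each $W(\kappa)$, and hence over $W(R)$. So the relations of $\Lambda_\bullet$ are generated in bounded degree, and $\Lambda_\bullet$ is finitely presented.

The associated sheaf $K$ is thus finitely presented and flat over $W(R)$, which means that $\Orb^r/K\in\WQuot^\Phi_G(R)$. Comparing colengths again gives $H^0(K(m))=\Lambda$. We have shown that $\WQuot^\Phi_G$ is the subfunctor of $\Gr$ consisting of the maps with image in $\Sigma$.

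By Lemma \ref{lem:length}, $\Sigma$ is an intersection of constructible sets. By Lemma \ref{lem:flat}\eqref{f:val}, a Witt-flat quotient over the fraction field of a perfect valuation ring extends over that ring. The extension has the same Hilbert polynomial and $\Gr$ is separated, so $\Sigma$ is stable under specialization. Therefore $\Sigma$ is closed.

For general $X$ and $G$, we may twist and assume that $G$ is a quotient of $\Orb_\PP^r$. For some $t\geq m$, the kernel is generated by finitely many elements of $H^0(\PP,\Orb(t))^r$. A quotient of $\Orb^r$ factors through $G$ exactly when these elements lie in $\Lambda_t$. In a local basis of $\Lambda_t$, this asks that finitely many elements of $W(R)[1/p]$ lie in $W(R)$, which is a closed condition.
\end{proof}

\section{Connectedness}\label{sec:conn}
In this section we prove Theorem \ref{thm:conn}, and we may assume that $k$ is algebraically closed. We will degenerate a subscheme so that its intersection with the special fiber grows. The direction of each degeneration is supplied by the following lemma.

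\begin{lem}\label{lem:normal}
Let $\overline J$ be a non-zero ideal sheaf on $\PP^N_k$, and let $Y\subseteq\PP^N_k$ be a non-empty closed subscheme. Then $\Hom(\overline J,\Orb_Y)\neq0$.
\end{lem}
\begin{proof}
Choose vectors $y$ and $z$ that represent a point of $Y$ and a point outside $V(\overline J)$, and a matrix $A$ with $Ay=z$. Let $D=k[s]_{(s)}$. The invertible matrix $1+sA$ defines a morphism $\gamma\colon Y\times\spec D\to\PP^N_k$, which is the inclusion of $Y$ when $s=0$.

The map $\gamma^*\overline J\to\Orb_{Y\times\spec D}$ is non-zero, because $y+sz$ does not generically lie in $V(\overline J)$. Divide this map by the largest power of $s$ that divides it, and then set $s=0$. The result is a non-zero map $\overline J|_Y\to\Orb_Y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:conn}]
Write the ideal of a $k$-point of $\WHilb^\Phi_\PP$ as $p^eJ$, where the image $\overline J$ of $J$ in $\Orb/p$ is non-zero. Then $\Orb/J$ has Hilbert polynomial
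\[
\Phi_e(t)=\Phi(t)-e\tbinom{t+N}{N}.
\]
In particular, $e$ is bounded. Multiplication of ideals by $p^e$ defines a morphism $\WHilb^{\Phi_e}_\PP\to\WHilb^\Phi_\PP$.

Call the point \emph{standard} if $p\in J$. In that case the coefficient of $t^N$ in $\Phi_e$ is zero, so $e$ is determined by $\Phi$. By Lemma \ref{lem:flat}\eqref{f:p}, the standard points form the image of the perfection of the ordinary Hilbert scheme of $\PP^N_k$ with polynomial $\Phi_e$. That scheme is connected by Hartshorne's theorem \cite{Har66}. It is thus enough to join every point to a standard one.

Suppose that $p\notin J$. Let $j\geq1$ be maximal with $p^j\notin J$, and put $J^+=J+(p^j)$. Then $J^+/J\cong\Orb_Y$ for a non-empty closed subscheme $Y\subseteq\PP^N_k$. Let $\pi\colon J^+\to\Orb_Y$ be the projection, so that $\pi(p^j)=1$. The image of $J^+$ in $\Orb/p$ is again $\overline J$. By Lemma \ref{lem:normal}, there is a non-zero map $\varphi\colon\overline J\to\Orb_Y$. Let $\psi\colon J^+\to\Orb_Y$ be its composite with $J^+\to\overline J$. Then $\psi(p^j)=0$.

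Both $\pi$ and $\psi$ factor through the coherent sheaf $E=J^+/pJ^+$ on $\PP^N_k$. For $(\lambda:\mu)\in\PP^1_k$ with $\lambda\neq0$, the map $\lambda\pi-\mu\psi\colon E\to\Orb_Y$ is surjective. This gives a morphism from $\Aff^1_k$ to the ordinary Quot scheme of $E$, and it extends to $\PP^1_k$.

An $R$-flat finitely presented quotient $Q$ of $E_R$ defines an ideal $J'=\ker(J^+_R\to Q)$. The sheaf $\Orb/J'$ is an extension of $(\Orb/J^+)_R$ by $Q$, so it is Witt-flat. We obtain a morphism from the perfection of $\PP^1_k$ to $\WHilb^{\Phi_e}_\PP$ that sends $(1:0)$ to $J$. Let $J_\infty$ be the image of $(0:1)$.

Over the local ring $k[\lambda]_{(\lambda)}$, the kernel of the flat family of quotients of $E$ is the kernel of $\lambda\pi-\psi$. Setting $\lambda=0$, we see that $\psi(J_\infty)=0$. Hence
\[
\overline{J_\infty}\subseteq\ker\varphi\subsetneq\overline J.
\]

We replace $p^eJ$ by $p^eJ_\infty$ and repeat. If $\overline{J_\infty}=0$, then $e$ increases, and this can happen only finitely often. While $e$ stays fixed, Lemma \ref{lem:reg} gives an $m$ such that every $J(m)$ is globally generated. Then every $\overline J(m)$ is globally generated too, so $\dim H^0(\overline J(m))$ drops at each step. The process therefore ends at a standard point.
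\end{proof}

\appendix
\section{Perfect algebraic stacks and spaces}\label{app}
In ordinary algebraic geometry, a geometric stack with values in groupoids is an Artin stack, and one with values in sets is an algebraic space. The usual proofs rely on differentials, which vanish on perfect schemes. Here we give the substitutes that we need. In this appendix, $\Aff^N$ denotes perfect affine space.

\begin{prop}\label{prop:stack}
A geometric perfect stack $\cX$ over $k$ with quasi-affine diagonal is a perfect algebraic stack, locally of finite type.
\end{prop}
\begin{proof}
Let $Y\to T$ be a morphism of quasi-compact and quasi-separated perfect schemes that is smooth in the inductive sense of \cite{TV08}. We claim that $Y\times\Aff^N\to T$ is perfectly smooth for some $N$.

We use induction on the level of smoothness. There is a smooth surjection $Y'\to Y$ of lower level, with $Y'$ affine and perfectly smooth over $T$. After multiplying open and closed pieces of $Y'$ by affine spaces, we may assume that $Y'\to Y$ is perfectly smooth of pure relative dimension $N$. Then $Y'$ is \'etale-locally \'etale over $Y\times\Aff^N$. So the open locus $\Omega\subseteq Y\times\Aff^N$ where the map to $T$ is perfectly smooth surjects onto $Y$.

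The formation of $\Omega$ commutes with finite extensions of $k$. Hence $\Omega\otimes_k\bar k$ is stable under translation by $\bar k^N$. This group has dense orbits on each geometric fiber over $Y$, so $\Omega=Y\times\Aff^N$. This proves the claim.

Now let $U\to\cX$ be a smooth affine chart. By the claim, $U\times\Aff^N\to\cX$ becomes perfectly smooth after base change to $U$, for some $N$. Since $U$ surjects onto its open image as an \'etale sheaf, $U\times\Aff^N\to\cX$ is perfectly smooth. These morphisms form the required atlas.
\end{proof}

\begin{prop}\label{prop:space}
Let $\cX$ be a perfect algebraic stack, locally of finite type over $k$, whose diagonal is a closed immersion. If $\cX$ satisfies descent for perfectly finite surjections, then it is a perfect algebraic space.
\end{prop}
\begin{proof}
We use the slicing and splitting steps of Keel and Mori \cite{KM97}, and then a theorem of Koll\'ar. Let $U\to\cX$ be perfectly smooth of pure relative dimension $d$, with $U$ affine and pfp over $k$. Let $u\in U$ be a closed point. Its equivalence class is closed in $U$ and has dimension $d$. Choose $d$ functions on $U$ whose zero locus $V$ meets this class with $u$ as an isolated point. After shrinking $V$, the morphism $V\to\cX$ is affine and quasi-finite.

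After base change to an affine scheme $T$, this morphism is \'etale-locally the perfection of a quasi-finite $T$-scheme cut out by $d$ equations in a smooth $T$-scheme of relative dimension $d$. Such a scheme is flat over $T$. So $V\to\cX$ is universally open. It suffices to find an \'etale morphism from a scheme onto its image.

For $T\to\cX$, let $g\colon V\times_\cX T\to T$ be the projection. The open and closed subsets of the source that are perfectly finite over $T$ are the sections of the constructible sheaf $g_!(\Z/2)$. The formation of this sheaf commutes with base change \cite[XVII.6.1]{SGA4}. So these subsets are parameterized by a representable, quasi-compact and \'etale morphism $H\to\cX$.

Because $g$ is open, the image in $T$ of such a subset is open and closed. Applying this to symmetric differences, we see that $H\to\cX$ is separated, and hence quasi-affine. The non-empty subsets form an open and closed part $\cX'\subseteq H$, which has the same image in $\cX$ as $V$.

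Let $V'\subseteq V\times_\cX\cX'$ be the universal subset. It is a quasi-affine pfp $k$-scheme, and $V'\to\cX'$ is a perfectly finite surjection. So $V'\times_{\cX'}V'$ is the perfection of a finite set-theoretic equivalence relation on a quasi-affine $k$-scheme of finite type. In positive characteristic, such a relation has a geometric quotient, which is a scheme \cite[Thm.~6 and Cor.~48]{Kol12}. Let $Q$ be its perfection.

Then $V'\to Q$ is a perfectly finite surjection. We have $V'\times_QV'=V'\times_{\cX'}V'$, since these are reduced closed subschemes of $V'\times V'$ with the same points. Consider the topology generated by \'etale covers and perfectly finite surjections. Perfect schemes are sheaves for it \cite[\S4]{BS17}, and so is $\cX$. Hence $\cX'$ is a sheaf as well. Both $\cX'$ and $Q$ are the quotient sheaf of $V'$ by the same relation, so $\cX'\cong Q$.
\end{proof}

\end{document}
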